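# Sharper lower bounds for relaxed locally decodable codes

Claude

*Autonomous unpublished manuscript*

## Abstract

We improve the best known lower bounds on the length $n$ of a $q$-query relaxed locally decodable code with $k$ message bits. The bounds hold for nonlinear codes and for adaptive decoders with two-sided error.

At constant rate we prove $q=\Omega(\log k)$, improving $\Omega(\log k/\log\log k)$. For binary codes we multiply the constant in the known exponent $1+\Omega(1/q)$ by $3/2$, and by nearly $2$ when the soundness error is a small constant. In particular, under the definition used by Gur and Lachish, $n=\tilde\Omega(k^{1+1/(q-1)})$. For alphabets with polylogarithmic-length symbols we determine the optimal constant by giving a matching construction.

## 1. Introduction

Let $0\le s<c\le1$, $0<\delta\le 1$ and $|\Sigma|\ge2$. A map $C:\{0,1\}^k\to\Sigma^n$ is a **$(q,\delta,c,s)$-relaxed locally decodable code** (RLDC) if some randomized decoder $D$, making at most $q$ adaptive queries and answering in $\{0,1,\bot\}$, satisfies the following for all $x$ and $i$:

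- $\Pr[D^{C(x)}(i)=x_i]\ge c$;
- $\Pr[D^z(i)=1-x_i]\le s$ for every $z$ within Hamming distance $\delta n$ of $C(x)$.

Throughout,
$$\sigma=1-s/c .$$
The setting of Gur and Lachish [GL] is $|\Sigma|=2$, $c=1$, $s=1/3$.

### Previous results

Ben-Sasson, Goldreich, Harsha, Sudan and Vadhan [BGHSV] introduced RLDCs. Length $k^{1+O(1/q)}$ is achievable [BGHSV, AS, G24]. At constant rate, $(\log k)^{2+o(1)}$ queries suffice ([CY], building on [KM]).

Gur and Lachish proved the first lower bound, $n\ge k^{1+2^{-O(q)}}$. Dall'Agnol, Gur and Lachish [DGL] improved the exponent to $1+\Omega(1/(q^2\log^2q))$, and Goldreich [G23] obtained $1+\Omega(1/q^2)$ for nonadaptive decoders. The best known general bounds are due to Goldberg, Gur and Saraogi.

- For nonadaptive decoders with $c=1$, [GGS1] proves $n=\tilde\Omega(k^{1+1/\lceil q/\sigma\rceil})$.
- For general binary RLDCs with $(c,s)=(2/3,1/3)$, [GGS2] proves
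$$n=\Omega_\varepsilon\big(q^{-2}(k/\log k)^{1+1/((2+\varepsilon)q)}\big),$$
with an extension to other $c,s$.

At constant rate, both give $q=\Omega(\log k/\log\log k)$.

### New results

**Theorem 1 (all alphabets).** Let $C$ be a $(q,\delta,c,s)$-RLDC. Let $L\ge1$ be an integer with $g:=c\,(1-\frac q{L+1})-s>0$. Then
$$k=O\big(g^{-6}\,(\log|\Sigma|)^2\; n\,(\delta n)^{-1/L}\big),$$
where the implied constant is absolute.

There is no loss of a factor of $q$ or $\log n$. Taking $L=\lfloor 2q/\sigma\rfloor$ gives $g\ge(c-s)/2$, so $(\delta n)^{1/L}=O(n/k)$ for fixed $c,s,\Sigma$. This proves the following.

**Corollary (constant rate).** For fixed $\delta,c,s,\Sigma$, every RLDC has $q=\Omega(\log k/\log(2+n/k))$. In particular, $n=O(k)$ implies $q=\Omega(\log k)$.

For fixed $q\ge2$ and $\delta,c,s$, taking $L=\lfloor q/\sigma\rfloor$ instead gives
$$n=\Omega\Big((k/\log^2|\Sigma|)^{1+1/(\lfloor q/\sigma\rfloor-1)}\Big).\tag{1}$$
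For binary codes we obtain a polynomially stronger bound.

**Theorem 2 (binary codes).** Fix $q,\delta,c,s$. Let
$$L=\Big\lfloor\frac{2q+1}{3\sigma}\Big\rfloor,\qquad\text{or, if }\sigma>\sqrt{1-\sigma},\qquad L=\Big\lfloor\frac{q+1}{2(\sigma-\sqrt{1-\sigma})}\Big\rfloor .$$
For either choice, every binary $(q,\delta,c,s)$-RLDC satisfies $k=O(n^{1-1/L}\log n)$.

For fixed $q\ge 2$, the resulting values of $\alpha$ in $n=\tilde\Omega(k^{1+\alpha})$ are as follows.

| $(c,s)$ | Previous $\alpha$ | Theorem 2 |
|---|---|---|
| $(1,1/3)$ | $1/\lceil 3q/2\rceil$ [GGS1, nonadaptive] | $1/(q-1)$ |
| $(2/3,1/3)$ | $1/((2+\varepsilon)q)$ [GGS2] | at least $3/(4q-1)$ |
| $(1,s)$, $s<1/4$ | $1/\lceil q/(1-s)\rceil$ [GGS1, nonadaptive] | at least $(2-4\sqrt s)/(q+1)$ |

The limiting constant $2$ matches the best known lower bound $\tilde\Omega(k^{1+2/(q-2)})$ for *ordinary* locally decodable codes [KW, BHKL, JM].

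For larger alphabets, the constant in (1) is optimal.

**Theorem 3 (matching construction).** Fix $q\ge2$, $0<s<c\le1$ and $\varepsilon>0$. Put $\ell=\max\{q-1,\lceil (q-2)/\sigma\rceil-1\}$. For some $\delta>0$ and all large $k$, there is a $(q,\delta,c,s)$-RLDC with $\log|\Sigma|=(\log k)^{O(1)}$ and $n\le k^{1+1/\ell+\varepsilon}$.

Over such alphabets, the infimum of achievable exponents is therefore $1+\sigma/q+O_\sigma(q^{-2})$. It equals $q/(q-1)$ exactly when $q/(q+1)<\sigma<1$.

We do not determine the optimal constant for binary codes, and the constant-rate gap between $\log k$ and $(\log k)^{2+o(1)}$ remains open. Stronger bounds are known in some special cases, including two-query binary codes [BBC+] and certain codes with soundness error exponentially small in $q$ [GKMM, CLM].

### Ideas and credit

Theorem 1 follows the plan of [GL]: sample a codeword and guess its values on a small kernel. We use the grouping of coordinates into levels from [GGS1], and inverse-probability weights and bit-by-bit decoding as in [GGS2].

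For an adaptive decoder, the *location* of the kernel is unknown, and a union bound over locations loses a logarithm. Our new tool is a uniqueness lemma for kernels. It replaces that union bound with a sample-compression argument in the style of Littlestone and Warmuth [LW].

Theorem 2 uses the idea of Kerenidis and de Wolf [KW] that a quantum encoding reveals a parity at the sampling cost of half its variables. We show how to extract enough parities at once to test every kernel assignment. We also use relaxed soundness, applied to a global sign flip of several levels, to cancel the parities that are too expensive.

## 2. Preliminaries

Both lower bounds construct a short encoding of $x$ from which any chosen bit can be recovered. We then apply the standard random access bound (see [N]).

**Fact 4.** Let $X$ be uniform on $\{0,1\}^k$, and let $Z$ be a classical or quantum encoding of $X$. If for every $i$ some measurement of $Z$ returns $X_i$ with probability at least $2/3$, then $I(X;Z)\ge k/13$.

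Indeed, independence, data processing and Fano's inequality give $I(X;Z)\ge\sum_iI(X_i;Z)\ge(1-H_2(1/3))k$, where $H_2$ is binary entropy.

Fix $i$ and write $w=C(x)$. The decoder $D(i)$ is a distribution $\nu$ on decision trees, and we consider only trees in its support. A tree **accepts** if it outputs $1$. If $x_i=1$, then $w$ is accepted with probability at least $c$. If $x_i=0$, then every word within distance $\delta n$ of $w$ is accepted with probability at most $s$.

**Levels.** Let $r\ge2$, and let $\mu:[n]\to[0,1]$ satisfy $\sum_v\mu(v)\le q$. A coordinate $v$ has *level* $j\ge1$ if $r^{-j}<\mu(v)\le r^{-j+1}$. For an integer $\theta\ge0$, let $K_\theta$ be the set of coordinates of level at most $\theta$. Then
$$|K_\theta|\le qr^\theta,\qquad \sum_{\theta\ge0}|K_\theta|r^{-\theta}\le\sum_v2\mu(v)\le2q.\tag{2}$$

For $Q\subseteq[n]$, let $N_Q(\theta,j)$ count the elements of $Q$ with level in $\{\theta+1,\dots,\theta+j\}$. Call $\theta$ **crowded for $Q$** if $N_Q(\theta,j)\ge j$ for some $j\ge1$. The next lemma is a form of the good-boundary argument of [GGS1].

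**Lemma 5.** At most $|Q|$ integers are crowded for $Q$.

*Proof.* Take the least crowded $\theta$, with witness $j$. Charge the integers $\theta,\dots,\theta+j-1$ to $j$ distinct elements of $Q$ in levels $\theta+1,\dots,\theta+j$. Repeat with the least crowded integer that is at least $\theta+j$. Later steps use only levels above $\theta+j$, so no element is charged twice. ∎

## 3. Proof of Theorem 1

Put $\eta=g/8$, so that $s+8\eta\le1$. Let $S\subseteq[n]$ contain each coordinate independently with probability $p$, to be chosen below. We construct a test that recovers $x_i$ from $(S,w|_S)$.

### 3.1 Kernels are unique

Call $K\subseteq[n]$ a **core** of a list of sets $Q_1,\dots,Q_t$ if:

1. the sets $Q_j\setminus K$ are pairwise disjoint;
2. every $A\subseteq K$ meets $Q_j$ for at least $3|A|$ indices $j$.

Let $Q(\rho,z)$ be the set queried by the tree $\rho$ on the word $z$. For $h\in\Sigma^n$, let $w[K\leftarrow h]$ agree with $h$ on $K$ and with $w$ elsewhere. Call $K$ a **solution** for $(w,h;\rho_1,\dots,\rho_t)$ if it is a core of the sets $Q(\rho_j,w[K\leftarrow h])$. Note that these sets themselves depend on $K$.

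**Lemma 6.** Each $(w,h;\rho_1,\dots,\rho_t)$ has at most one solution.

*Proof.* Suppose $K\ne K'$ are solutions, and let $A=K\triangle K'$. The two corresponding words agree outside $A$. Hence the two executions of any tree make the same queries up to and including their first query in $A$. Let $J$ be the set of indices whose executions query $A$. It is the same for both words.

Map each $j\in J$ to its first query in $A$. This map is injective. Indeed, by condition 1, an element of $K\setminus K'$ is queried by at most one execution on $w[K'\leftarrow h]$, and symmetrically for $K'\setminus K$. Thus $|J|\le|A|$. But condition 2 gives
$$|J|\ge3\max\{|K\setminus K'|,|K'\setminus K|\}\ge\tfrac32|A|,$$
a contradiction. ∎

### 3.2 The test

For $t\ge0$, choose $h\in\Sigma^n$ uniformly and $\rho_1,\dots,\rho_t\sim\nu$ independently. Let $\mathcal E$ be the event that a solution $K$ exists, $|K|\le\delta n$, and all $t$ trees accept $w[K\leftarrow h]$. On $\mathcal E$, let $P$ be the set of all coordinates that these executions query outside $K$. Define
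$$Y_t=\mathbb E_{h,\rho_1,\dots,\rho_t}\Big[\mathbf 1_{\mathcal E}\,\eta^{3|K|}\,p^{-|P|}\,\mathbf 1\{P\subseteq S\}\Big].$$

The number $Y_t$ is determined by $(S,w|_S)$. To compute the integrand, try every $K$ and abandon the simulation at any query outside $K\cup S$.

The test outputs $1$ if
$$Y_t\ge\frac{10}{\eta}(s+2\eta)^t\quad\text{for some }t\ge0,$$
and outputs $0$ otherwise.

**Lemma 7.** If $x_i=0$, the test outputs $1$ with probability at most $1/10$.

*Proof.* Averaging over $S$ gives $\mathbb E_SY_t=\mathbb E[\mathbf 1_{\mathcal E}\,\eta^{3|K|}]$. Fix $h$, and suppose $\mathcal E$ holds.

By condition 2 and Hall's theorem, we can assign to each $v\in K$ three executions that query $v$, using no execution twice. Their indices form a set $J$ of size $3|K|$, and $K$ is also a solution for the sublist $(\rho_j)_{j\in J}$. By Lemma 6, this sublist determines $K$.

Now fix any $J\subseteq[t]$ and condition on $(\rho_j)_{j\in J}$. If this sublist has a solution $K$ of size at most $\delta n$, the remaining trees all accept the fixed word $w[K\leftarrow h]$ with probability at most $s^{t-|J|}$. Therefore
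$$\mathbb E_SY_t\le\sum_{J\subseteq[t]}\eta^{|J|}s^{t-|J|}=(s+\eta)^t.$$
By Markov's inequality, the test outputs $1$ with probability at most
$$\frac\eta{10}\sum_{t\ge0}\Big(\frac{s+\eta}{s+2\eta}\Big)^t=\frac{s+2\eta}{10}\le\frac1{10}.\qquad∎$$

Put $\Gamma=\eta^{-1}\ln(8|\Sigma|\eta^{-6})$.

**Lemma 8.** Let $K^*\subseteq[n]$ have size $d\le\delta n$. Let $G$ be a set of trees accepting $w$, with $\nu(G)\ge s+7\eta$. For $\rho\in G$ put $P(\rho)=Q(\rho,w)\setminus K^*$, and write $\rho\sim\rho'$ if $P(\rho)\cap P(\rho')\ne\emptyset$. Suppose that
$$\Delta:=\sum_{\substack{(\rho,\rho')\in G^2\\ \rho\sim\rho'}}\nu(\rho)\nu(\rho')\,p^{-|P(\rho)\cap P(\rho')|}\le\frac{\eta^2}{10\,\Gamma\,(d+1)}.$$
Then the test outputs $1$ with probability at least $4/5$.

*Proof.* Let $m$ be the least integer such that
$$e^{\eta m}>\frac{10}\eta\,(8|\Sigma|\eta^{-6})^d.\tag{3}$$
Then $1\le m\le\Gamma(d+1)$, so $\Delta\le\eta^2/(10m)$. For $\rho\in G$ define the weight
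$$y(\rho)=\nu(\rho)\,p^{-|P(\rho)|}\,\mathbf 1\{P(\rho)\subseteq S\}.$$
The weight of a tuple is the product of the weights of its entries.

The total weight $y(G)$ has mean $\nu(G)$ and variance at most $\Delta$. The sum $\sum_{\rho\sim\rho'}y(\rho)y(\rho')$ has mean $\Delta$. By Chebyshev's and Markov's inequalities, with probability at least $4/5$,
$$s+6\eta\le y(G)\le2,\qquad\sum_{\rho\sim\rho'}y(\rho)y(\rho')\le\eta^2/m.$$
Fix such an $S$. We show that the test outputs $1$.

*Disjoint tuples have large weight.* Discard every $\rho$ with $\sum_{\rho'\sim\rho}y(\rho')>\eta/m$. This removes weight at most $\eta$. Choose $m$ of the remaining trees in turn, requiring the sets $P(\rho_j)$ to be pairwise disjoint. At each step the earlier choices exclude weight at most $\eta$. So the $m$-tuples with disjoint sets $P(\rho_j)$ have total weight at least $(s+4\eta)^m$.

*Each such tuple can be pruned to have a core.* Start with $K=K^*$. While some $A\subseteq K$ meets fewer than $3|A|$ of the remaining sets $Q(\rho_j,w)$, delete $A$ from $K$ and delete those entries from the tuple. In total, at most $3d$ entries are deleted. At the end, $K\subseteq K^*$ is a core of the remaining query sets, and $Q(\rho_j,w)\setminus K=P(\rho_j)$ for each of them.

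Let $W_t$ be the total weight of tuples in $G^t$ that admit a set $K$ with these final properties. Summing over the deleted positions and their entries gives
$$(s+4\eta)^m\le\sum_{j\le\min(3d,m)}\binom mj2^j\,W_{m-j}.\tag{4}$$

*Pruned tuples contribute to the test.* Take a tuple of positive weight counted by $W_t$, with its set $K$. With probability at least $|\Sigma|^{-d}$, the word $h$ agrees with $w$ on $K$. In that case $\mathcal E$ holds with solution $K$, and $P$ is the disjoint union of the sets $P(\rho_j)\subseteq S$. Hence $Y_t\ge(\eta^3/|\Sigma|)^d\,W_t$.

Suppose the test outputs $0$. Using $2^j\le(2/\eta)^{3d}\eta^j$ for $j\le 3d$ in (4), we obtain
$$(s+4\eta)^m\le\frac{10}\eta(8|\Sigma|\eta^{-6})^d\sum_{j=0}^m\binom mj\eta^j(s+2\eta)^{m-j}=\frac{10}\eta(8|\Sigma|\eta^{-6})^d(s+3\eta)^m.$$
Since $(s+3\eta)/(s+4\eta)\le1-\eta\le e^{-\eta}$, this contradicts (3). ∎

### 3.3 Choosing the parameters

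Set
$$r=(\eta\delta n/2)^{1/L},\qquad\Lambda=60\,\Gamma\eta^{-3},\qquad p=\Lambda/r.$$
Then $p=O(\eta^{-6}\log|\Sigma|)\,(\delta n)^{-1/L}$, so it suffices to prove $k\le13pn\log|\Sigma|$. If $p\ge1$, this holds because $c>s$ makes $C$ injective. Assume $p<1$, so that $r>\Lambda\ge2$.

Suppose $x_i=1$. Define levels using $\mu(v)=\Pr_{\rho\sim\nu}[v\in Q(\rho,w)]$. These levels depend on $w$, but the test does not use them.

Let $G_\theta$ consist of the trees $\rho$ that accept $w$ and for which $\theta$ is not crowded for $Q(\rho,w)$. For uniform $\theta\in\{0,\dots,L\}$, Lemma 5 and (2) give
$$\mathbb E_\theta\,\nu(G_\theta)\ge c\Big(1-\frac q{L+1}\Big)=s+8\eta,\qquad\mathbb E_\theta\,|K_\theta|r^{-\theta}\le\frac{2q}{L+1}\le2.$$
So some $\theta$ has $\nu(G_\theta)-\frac\eta2|K_\theta|r^{-\theta}\ge s+7\eta$. Take $G=G_\theta$ and $K^*=K_\theta$. Then $\nu(G)\ge s+7\eta$ and $d\le2r^\theta/\eta\le\delta n$.

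For $\rho\in G$, list $P(\rho)$ as $v_1,v_2,\dots$ by nondecreasing level. Since $\theta$ is not crowded, $v_j$ has level at least $\theta+j+1$, so $\mu(v_j)\le r^{-\theta-j}$. If $v_j$ is the last element of this list that lies in $P(\rho')$, then $|P(\rho)\cap P(\rho')|\le j$. Consequently
$$\Delta\le\sum_{j\ge1}r^{-\theta-j}p^{-j}\le\frac{2r^{-\theta}}\Lambda\le\frac{\eta^2}{10\,\Gamma(d+1)},$$
where the last step uses $d+1\le3r^\theta/\eta$.

By Lemmas 7 and 8, every $x_i$ can be recovered from $Z=(S,w|_S)$ with probability at least $4/5$. Since $S$ is independent of $X$, we have $I(X;Z)\le pn\log|\Sigma|$. Fact 4 completes the proof of Theorem 1. ∎

## 4. Proof of Theorem 2

Identify $\Sigma$ with $\{\pm1\}$, and write $w^T=\prod_{v\in T}w_v$. We encode $x$ by a constant number of copies of the state
$$|\psi_w\rangle=\bigotimes_{v=1}^n\big(\sqrt{1-p}\,|0\rangle+\sqrt p\,w_v|1\rangle\big)=\sum_{S\subseteq[n]}\sqrt{\beta(S)}\,w^S|S\rangle.$$
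Here $\beta$ is the law of a set containing each coordinate independently with probability $p$.

### 4.1 Estimating many averages of parities

**Lemma 9.** For every $q\ge1$ and $0<\varepsilon<1$ there is $\Lambda\ge2$ with the following property. Let $r\ge2\Lambda$, $p=\Lambda/r$ and $R\ge1$. Let $\omega$ be a random element of a finite set $\Omega$, with associated sets $T(\omega)\subseteq[n]$ of size at most $q$. Suppose each $T(\omega)$ can be listed as $v_1,v_2,\dots$ so that
$$\Pr_{\omega'}[v_l\in T(\omega')]\le r^{-\lceil l/2\rceil}/R\quad\text{for every }l.\tag{5}$$
Let $\mathcal F$ be a family of at most $2^{qR}$ functions $\Omega\to\{-1,0,1\}$.

Then there is a measurement, independent of $w$, that on one copy of $|\psi_w\rangle$ estimates all the numbers $\mathbb E_\omega[f(\omega)w^{T(\omega)}]$, $f\in\mathcal F$, simultaneously to within $\varepsilon$ with probability at least $1-\varepsilon$.

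*Proof.* Put $\zeta=\varepsilon/12$. We will choose a constant $B\ge1$ large in terms of $q,\varepsilon$, and then $\Lambda$ large in terms of $q,\varepsilon,B$. Set
$$\alpha=2p^q(1-p)^q,\qquad M=\lceil BR/\alpha\rceil,\qquad m=\alpha M\in[BR,2BR],\qquad\tau=2Bq2^q/\Lambda .$$

*The measurement.* Draw independent copies $\omega_1,\dots,\omega_M$ of $\omega$. Split each list $T(\omega_j)$ into its odd and its even positions. Pad both parts to size $q$ with fresh dummy coordinates. Call the padded parts the two *halves*, and call their union $E_j$. Dummy coordinates have the known value $+1$, so we can prepare their qubits ourselves. Extend $w$, $\beta$ and $|\psi_w\rangle$ accordingly. Then $w^{E_j}=w^{T(\omega_j)}$.

Call $j$ *active* for $S$ if $S\cap E_j$ is one of the two halves. Let $J(S)$ be the set of active indices. Each index is active with probability $\alpha$.

First measure $J$, using the projections $\Pi_J=\sum_{S:J(S)=J}|S\rangle\langle S|$. The outcome has the law of $J(S)$ for $S\sim\beta$. Next measure every qubit in the Hadamard basis, and let $\Xi_j$ be the product of the resulting signs over $E_j$. For each $f$, output
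$$\frac1m\sum_{j\in J}f(\omega_j)\,\Xi_j .$$

*Collisions are rare.* A *collision* is an ordered pair of distinct active indices $j,j'$ with $E_j\cap E_{j'}\ne\emptyset$. Fix $\omega_j,\omega_{j'}$ with intersecting sets, and let $v_l$ be the last element of $T(\omega_j)$ that lies in $T(\omega_{j'})$. Each half of $E_j$ shares at most $\lceil l/2\rceil$ elements with $E_{j'}$. So, given that $S\cap E_j$ is a specified half, $j'$ is active with probability at most
$$\alpha\,p^{-\lceil l/2\rceil}(1-p)^{-q}\le\alpha\,2^qp^{-\lceil l/2\rceil}.$$
By (5), the expected number of collisions is at most
$$M^2\alpha^22^q\sum_{l=1}^q\frac{(rp)^{-\lceil l/2\rceil}}R\le\tau m.$$
Given the $\omega_j$, indices with disjoint sets $E_j$ are active independently. Hence $\mathbb E[|J|(|J|-1)]\le m^2+\tau m$. It follows that $|J|$ has mean $m$ and variance at most $(1+\tau)m$.

*Most measured parities are correct.* Fix $\omega_1,\dots,\omega_M$. The sign $\Xi_j$ is the outcome of the observable $X_j:|S\rangle\mapsto|S\triangle E_j\rangle$. On the sets for which $j$ is active, the map $S\mapsto S\triangle E_j$ exchanges the two halves, so it is a $\beta$-preserving involution. Therefore
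$$\mathbb E[\mathbf 1\{j\in J\}\,\Xi_j]=\sum_{J\ni j}\langle\psi_w|\Pi_JX_j\Pi_J|\psi_w\rangle=w^{E_j}\,\beta\{S:j\in J(S)=J(S\triangle E_j)\}.$$
It follows that
$$\Pr[j\in J,\ \Xi_j\ne w^{E_j}]=\tfrac12\,\beta\{S:j\in J(S)\ne J(S\triangle E_j)\}.$$
In the event on the right, $j$ belongs to a collision for $S$ or for $S\triangle E_j$. By the involution, the right side is at most the probability that $j$ belongs to a collision. Averaging over the $\omega_j$, the expected number of incorrect active parities is at most $\tau m$.

*The active indices are representative.* Let $F\subseteq\Omega$ have probability $\pi$. Let $Z_F$ count the active indices $j$ that have $\omega_j\in F$ and belong to no collision. Their sets $E_j$ are pairwise disjoint, so for each $t\ge1$,
$$\mathbb E[Z_F(Z_F-1)\cdots(Z_F-t+1)]\le(M\alpha\pi)^t=(m\pi)^t.$$
This is the usual bound for disjoint occurrences, as in [ET]. Taking $t=\lceil\zeta m\rceil$ and applying Markov's inequality gives
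$$\Pr[Z_F\ge(\pi+2\zeta)m]\le\Big(\frac\pi{\pi+\zeta}\Big)^t\le(1+\zeta)^{-\zeta m}.$$
Apply this to the three sets on which $f(\omega)w^{T(\omega)}$ equals $-1$, $0$ and $1$, for every $f\in\mathcal F$.

*Conclusion.* Except with probability at most
$$\frac{2\tau}\zeta+\frac{1+\tau}{\zeta^2B}+3\cdot2^{qR}(1+\zeta)^{-\zeta BR},$$
all of the following hold:

- there are at most $\zeta m$ collisions and at most $\zeta m$ incorrect active parities;
- $|J|\ge(1-\zeta)m$;
- $Z_F\le(\pi+2\zeta)m$ for each of the sets $F$ above.

Choosing $B$ and then $\Lambda$ large makes this failure probability at most $\varepsilon$, for all $R\ge1$.

Each such $F$ then receives at most $(\pi+3\zeta)m$ active indices. The three sets for a given $f$ partition $\Omega$, so each also receives at least $(\pi-7\zeta)m$. With correct parities the estimate would have error at most $10\zeta$. Incorrect parities add at most $2\zeta$. ∎

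### 4.2 A statistic that determines $x_i$

We may assume that $n$ is large, and that every tree makes exactly $q$ distinct queries on every path. A *leaf* is a pair $(\rho,a)$, where $a\in\{\pm1\}^q$ lists the answers.

Let $\mu(v)$ be the probability that the path to $(\rho,a)$ queries $v$, for $\rho\sim\nu$ and uniform $a$. Define levels using this $\mu$ and
$$r=(\delta n/q)^{1/L}.$$
These levels do not depend on $w$. By (2), $|K_L|\le\delta n$.

The **type at $\theta$** of a leaf with query set $Q$ is:

- $\infty$, if $N_Q(\theta,j)\ge2j$ for some $j\ge1$;
- $0$, if $N_Q(\theta,j)\le2j-2$ for all $j\ge1$;
- otherwise, the least $j\ge1$ with $N_Q(\theta,j)=2j-1$.

**Lemma 10.** Fix a leaf.

(a) If $A$ thresholds have finite positive type and $A'$ have type $\infty$, then $A+2A'\le q$.

(b) To each threshold $\theta$ of finite type $j\ge1$, associate the window of levels $\{\theta+1,\dots,\theta+j\}$, which contains $2j-1$ queries. These windows are pairwise disjoint.

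*Proof.* (a) Sort $Q$ by level and colour its elements alternately with two colours. A threshold of finite positive type is crowded for at least one colour class. A threshold of type $\infty$ is crowded for both. Apply Lemma 5 to each class.

(b) Suppose $\theta$ has finite type $j$, and let $\theta'=\theta+t$ with $1\le t<j$. By minimality of $j$, we have $N_Q(\theta,t)\le2t-2$. So $N_Q(\theta',j-t)\ge2(j-t)+1$, and $\theta'$ has type $\infty$. ∎

Let $\theta,j\ge0$ with $\theta+j\le L$, and let $\kappa\in\{\pm1\}^{K_\theta}$. Put $W=K_{\theta+j}\setminus K_\theta$. Choose a *single* uniform sign $\xi$, and form the word
$$z_v=\begin{cases}\kappa_v&v\in K_\theta,\\ \xi w_v&v\in W,\\ w_v&\text{otherwise.}\end{cases}$$
Let $V_{\theta,j}(\kappa,w)$ be the probability, over $\xi$ and $\rho\sim\nu$, that $z$ reaches an accepting leaf whose type at $\theta$ is $0$ or $j$. Let $V(w)$ be the maximum over all $\theta,j,\kappa$.

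Every such $z$ agrees with $w$ outside $K_L$. Hence
$$x_i=0\quad\Longrightarrow\quad V(w)\le s.\tag{6}$$

**Lemma 11.** For either choice of $L$ in Theorem 2, there is $\gamma=\gamma(q,c,s)>0$ such that $x_i=1$ implies $V(w)\ge s+\gamma$.

*Proof.* Put $\phi=V(w)/c$. Consider the random leaf reached on $w$, conditioned on acceptance. Let $\pi_j(\theta)$ be the probability that it has type $j$ at $\theta$.

Take $\kappa=w|_{K_\theta}$. When $\xi=1$ we have $z=w$, so
$$\pi_j(\theta)\le2\phi\qquad(\theta+j\le L).$$
A leaf of type $0$ has no query at level $\theta+1$, so flipping that level does not affect whether it is reached. Using $V_{\theta,1}$ and $V_{L,0}$, we get
$$\pi_0(\theta)+\tfrac12\pi_1(\theta)\le\phi\quad(\theta<L),\qquad\pi_0(L)\le\phi.$$
For $0\le j\le L$ put $a_j=\sum_{\theta=0}^{L-j}\pi_j(\theta)$. Then
$$2a_0+a_1\le2\phi(L+1),\qquad a_j\le2\phi(L+1).\tag{7}$$

Call $\theta\in\{0,\dots,L\}$ *exceptional* for a leaf if its type $j$ is finite and either $j\ge2$ or $\theta+j>L$. Let $e$ be the expected number of exceptional thresholds, and put $a_\infty=\sum_{\theta=0}^L\pi_\infty(\theta)$. Then $L+1=a_0+a_1+e+a_\infty$. Lemma 10(a) gives $a_1+e+2a_\infty\le q$. Together with (7), these imply
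$$2(1-\phi)(L+1)\le q+e.\tag{8}$$

By Lemma 10(b), each leaf has at most one exceptional threshold with $\theta+j>L$, because the window of such a threshold contains level $L+1$.

*First choice of $L$.* All but at most one of the exceptional windows contain at least three queries, and each contains at least one. They are disjoint, so $e\le(q+2)/3$. Then (8) gives
$$(1-\phi)(L+1)\le(2q+1)/3.\tag{9}$$

*Second choice of $L$.* We have $e\le1+\sum_{j=1}^La_j$, and Lemma 10(b) gives $\sum_{j=1}^L(2j-1)a_j\le q$. By (7),
$$\Big(\sum_{j=1}^La_j\Big)^2=\sum_{j=1}^La_j\Big(a_j+2\sum_{1\le t<j}a_t\Big)\le2\phi(L+1)\sum_{j=1}^L(2j-1)a_j\le2\phi(L+1)q.$$
Since $q\le2(L+1)$, we get $e\le1+2(L+1)\sqrt\phi$. Then (8) gives
$$2(1-\phi-\sqrt\phi)(L+1)\le q+1.\tag{10}$$

For the respective choices of $L$, inequalities (9) and (10) are false at $\phi=1-\sigma=s/c$. Their left sides are continuous and decreasing in $\phi$. So $\phi$ exceeds $s/c$ by at least a positive constant depending only on $q,c,s$. ∎

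### 4.3 Measuring the statistic

Fix $\theta,j$. If the leaf $(\rho,a)$ has queries $u_1,\dots,u_q$, the indicator that $z$ reaches it is
$$\prod_{l=1}^q\frac{1+a_lz_{u_l}}2=2^{-q}\sum_{U\subseteq[q]}a^Uz^{Q_U},\qquad Q_U=\{u_l:l\in U\}.$$

Let $\omega=(\rho,a,U)$, with $\rho\sim\nu$ and $a,U$ uniform. Call $\omega$ *live* if its leaf accepts, its type at $\theta$ is $0$ or $j$, and $|Q_U\cap W|$ is even. For live $\omega$ put
$$T(\omega)=Q_U\setminus K_\theta,\qquad f_\kappa(\omega)=a^U\kappa^{Q_U\cap K_\theta}.$$
Otherwise put $T(\omega)=\emptyset$ and $f_\kappa(\omega)=0$. Averaging over $\xi$ cancels exactly the terms with $|Q_U\cap W|$ odd. Therefore
$$V_{\theta,j}(\kappa,w)=2^q\,\mathbb E_\omega[f_\kappa(\omega)w^{T(\omega)}].$$

We claim that every $T=T(\omega)$ satisfies
$$N_T(\theta,t)\le2t-2\quad\text{for all }t\ge1.$$
This is immediate for leaves of type $0$, and for leaves of type $j\ge1$ when $t<j$. A leaf of type $j\ge1$ has an odd number of queries in $W$, whereas $|T\cap W|$ is even. So $T$ omits at least one of those queries. For $t\ge j$ this lowers the leaf's bound of $2t-1$ to $2t-2$, proving the claim.

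List $T$ by nondecreasing level. If its $l$-th element $v_l$ has level $\theta+t$, then $l\le2t-2$. Hence
$$\Pr_{\omega'}[v_l\in T(\omega')]\le\mu(v_l)\le r^{-\theta-t+1}\le r^{-\theta-\lceil l/2\rceil}.$$
This is (5) with $R=r^\theta$. By (2), there are at most $2^{qR}$ functions $f_\kappa$.

Apply Lemma 9 with $\varepsilon=\min\{2^{-q}\gamma/3,\ 1/(3(L+1)^2)\}$. Its hypothesis $r\ge2\Lambda$ holds for large $n$. Using one copy of $|\psi_w\rangle$ for each pair $(\theta,j)$, we estimate $V(w)$ to within $\gamma/3$ with probability at least $2/3$. By (6) and Lemma 11, this recovers $x_i$.

The parameter $p=\Lambda/r=\Theta(n^{-1/L})$ does not depend on $i$. So Fact 4 applies to $Z=|\psi_{C(X)}\rangle^{\otimes(L+1)^2}$. Averaged over $X$, each qubit has diagonal $(1-p,p)$, and hence entropy at most $H_2(p)$. By subadditivity,
$$k\le13\,I(X;Z)\le13(L+1)^2\,nH_2(p)=O(n^{1-1/L}\log n).\qquad∎$$

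## 5. Proof of Theorem 3

We use a consistency test along a random walk in a Reed–Muller code, in the spirit of [CGS, AS]. Storing a whole line in one symbol makes each step cost one query.

**Choosing which checks to run.** The code has $\ell+1$ tables. For $j\in[\ell]$, *link $j$* compares an entry of table $j$ with an entry of table $j+1$. The decoder reads at most one entry of each table, and it always reads table $1$.

If $\ell=q-1$, it tests every link. Otherwise it tests a uniformly random cyclic interval of $q-2$ links. An interval that does not wrap around touches $q-1$ tables. One that wraps around touches $q$ tables, including table $1$. So $q$ queries always suffice.

Each link is tested with probability $\lambda$, where $\lambda=1$ or $\lambda=(q-2)/\ell$. In both cases $\lambda>\sigma$. Put $\tau=(\lambda-\sigma)/2$ and $\delta=\tau/(\ell+1)$.

**The code.** For a large constant $B$, set
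$$b=\lceil(\log k)^B\rceil,\qquad a=\Big\lceil\frac{\log k}{\ell\log b}\Big\rceil,\qquad m=\ell a,\qquad d=mb.$$
Choose a prime field $\mathbb F$ with $|\mathbb F|-1\ge\ell d/\tau$ and $|\mathbb F|=O(d)$. Since $b^m\ge k$, we can place the message bits at distinct points of $\{0,\dots,b-1\}^m$ and put zeros at the other points. Let $f$ be the interpolating polynomial with individual degrees below $b$. Its total degree is at most $d$.

Write $\mathbb F^m=U_1\oplus\dots\oplus U_\ell$ with $\dim U_j=a$, and set $U_{\ell+1}=U_1$. Let $\Sigma$ be the set of univariate polynomials of degree at most $d$. For $1\le j\le\ell+1$, table $j$ is indexed by $(u,y)\in\mathbb F^m\times U_j$ and stores the polynomial $t\mapsto f(u+ty)$.

Then $\log|\Sigma|=(\log k)^{O(1)}$. Also $|\mathbb F|^m\le kb^\ell\,(O(m))^m\le k^{1+1/B+o(1)}$. For large $B$ and $k$ this gives
$$n=(\ell+1)|\mathbb F|^{m(1+1/\ell)}\le k^{1+1/\ell+\varepsilon}.$$

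**The decoder.** With probability $1-c$, output $\bot$. Otherwise let $u_0$ be the point holding $x_i$. Choose independent uniform $y_j\in U_j$ for $j\le\ell+1$ and $t_j\in\mathbb F\setminus\{0\}$ for $j\le\ell$. Put $u_j=u_{j-1}+t_jy_j$ for $j\le\ell$.

Let $g_j$ be the entry of the received word at position $(u_{j-1},y_j)$ of table $j$. Link $j$ holds if $g_j(t_j)=g_{j+1}(0)$. Choose the links to test independently of the walk. Output $g_1(0)$ if it is a bit and all tested links hold. Otherwise output $\bot$.

On a codeword, the decoder outputs $x_i$ with probability $c$.

**Soundness.** Fix a word within distance $\delta n$ of $C(x)$. Call $g_j$ *wrong* if $g_j(0)\ne f(u_{j-1})$.

The point $u_\ell$ is uniform in $\mathbb F^m$, so $g_{\ell+1}$ comes from a uniform position of its table. It is therefore wrong with probability at most $(\ell+1)\delta=\tau$.

For $j\le\ell$, a wrong $g_j$ differs from the true restriction of $f$ to its line, and $t_j$ is independent of $(u_{j-1},y_j)$. So the event that $g_j$ is wrong and $g_j(t_j)=f(u_j)$ has probability at most $d/(|\mathbb F|-1)\le\tau/\ell$.

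Suppose none of these events occurs and $g_1$ is wrong. Then for some $j$, the entry $g_j$ is wrong while $g_{j+1}$ is not, and link $j$ fails. That link is tested with probability $\lambda$. Thus the decoder outputs the wrong bit with probability at most
$$c\,(1-\lambda+2\tau)=c\,(1-\sigma)=s.\qquad∎$$
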